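\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}

\begin{document}

\title{Fluctuations of linear eigenvalue statistics of $\beta$ matrix models\\ with an arbitrary real analytic potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the generating functional of linear eigenvalue statistics of $\beta$ matrix models, up to a relative error $O(n^{-\kappa})$, for every $\beta>0$, every confining real analytic potential, and test functions of class $C^{1,\gamma}$. The potential need not be generic. The equilibrium density may have several cuts, interior zeros and degenerate edges, and the effective potential may vanish outside the support. We also find the law of the number of eigenvalues near each such outside point.
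\end{abstract}

\section{Introduction and main results}\label{s:1}

For $\beta>0$, the $\beta$ matrix model with potential $V$ is the probability density on $\mathbb R^n$
\begin{equation}\label{p}
p_{n,\beta}(\lambda_1,\dots,\lambda_n)=Q_{n,\beta}^{-1}[V]\prod_{i}e^{-n\beta V(\lambda_i)/2}\prod_{i<j}|\lambda_i-\lambda_j|^\beta .
\end{equation}
We write $\mathbf E_{n,\beta}$ for the expectation. Our only assumption is the following.

\medskip\noindent\textbf{Condition C1.} \textit{$V$ is real analytic on $\mathbb R$, and $\liminf_{|\lambda|\to\infty}V(\lambda)/\log|\lambda|>2$.}
\medskip

Let $(\cdot,\cdot)$ be the pairing of functions with densities or measures, and put
\[
L[\eta](z)=\int\log|z-\mu|\,\eta(d\mu),\qquad L[\eta,\eta']=(L[\eta],\eta').
\]
The equilibrium density $\rho$ maximizes $L[\eta,\eta]-(V,\eta)$ over probability measures. We denote the maximum by $\mathcal E[V]$ and the support of $\rho$ by $\sigma$. After adding a constant to $V$ we have (see \cite{ST})
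\begin{equation}\label{zeta}
\zeta:=V/2-L[\rho]\ge0\ \text{ on }\mathbb R,\qquad \zeta=0\ \text{ on }\sigma .
\end{equation}
Under C1 there is a real analytic function $R$ such that $\pi\rho=\sqrt{\max\{-R,0\}}$, and $(\zeta')^2=R$ outside $\sigma$ (see \cite{DKM}). The zeros of $R$ are isolated and of finite order, which gives the two facts below.

\smallskip
(S1) The set $\{\rho>0\}$ is a finite union of bounded open intervals, which we call \emph{pieces}. Its closure $\sigma$ is a union of disjoint segments $\sigma_1,\dots,\sigma_q$, the \emph{cuts}. Adjacent pieces of one cut are separated by an \emph{interior zero} of $\rho$. The function $\rho$ is H\"older continuous on $\mathbb R$, so $L[\rho]$ is Lipschitz on $\mathbb C$. At distance $d$ from $\{\rho=0\}$ we have $\rho\ge cd^{C}$ and $|\rho^{(j)}|\le Cd^{-C}$, $j\le4$.

\smallskip
(S2) Outside $\sigma$ the function $\zeta$ has finitely many zeros $e_1,\dots,e_p$, the \emph{outposts}, and
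\begin{equation}\label{out}
\zeta(\lambda)=a_s(\lambda-e_s)^{2m_s}\big(1+O(\lambda-e_s)\big),\qquad a_s>0,\quad m_s\in\mathbb N .
\end{equation}
For a small fixed $\varepsilon$, the closed $\varepsilon$-neighborhoods $\sigma_{\alpha,\varepsilon}$ of the cuts are disjoint, and on their union $\sigma_\varepsilon$ we have $\zeta\ge c\,\mathrm{dist}(\cdot,\sigma)^C$.

\smallskip
The potential is called \emph{generic} if there are no interior zeros, no outposts, and $\rho$ vanishes like a square root at each edge. Otherwise it is called \emph{critical}. Our object is the generating functional
\begin{equation}\label{Z}
Z_{n,\beta}[h]=\mathbf E_{n,\beta}\big\{e^{\beta(h,\xi)/2}\big\},\qquad \xi:=\sum_i\delta_{\lambda_i}-n\rho .
\end{equation}

For generic potentials its behavior is known. Johansson \cite{Jo} proved the central limit theorem in the one-cut case. Shcherbina \cite{S:13} treated several cuts: for $h$ with six derivatives she showed that $Z_{n,\beta}[h]$ is asymptotically a Gaussian factor times a ratio of theta functions, and she found $\log Q_{n,\beta}[V]$ up to $o(1)$. Genericity is her Condition C2. Under the same condition, Borot and Guionnet \cite{BG} obtained expansions to all orders.

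Critical potentials are accessible for $\beta=2$ through orthogonal polynomials; see \cite{DKMVZ,BD}, and \cite{Ey,Cl,BL} for outposts. For general $\beta$ the closest results are the following two. Bekerman, Lebl\'e and Serfaty \cite{BLS} allow interior zeros and degenerate edges, but no outposts. They prove a central limit theorem for those $h$ which satisfy $q-1$ linear conditions coming from the gaps and further linear conditions at each critical point. The smoothness they require grows with the order of degeneracy. They ask whether the further conditions are necessary, and what the fluctuations are when these fail. Fan, Guionnet, Song and Wang \cite{FGSW} consider an otherwise generic potential, convex near $\sigma$, with one outpost and $m_1=1$. They show that the outpost is asymptotically empty for $\beta>1$ and occupied for $\beta<1$, and leave $\beta=1$ open. The fluctuations of critical models are still described as not fully understood in \cite{BGG}.

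Here we remove the genericity condition altogether. Fix $\gamma\in(0,1/2]$ and let $\|h\|$ be the norm of $C^{1,\gamma}(\sigma_\varepsilon)$. All test functions are real. For $\Delta\in\mathbb R^q$, let $\eta=\eta_{h,\Delta}$ be the signed density on $\sigma$ such that, with some constants $c_\alpha$,
\begin{equation}\label{eta}
2L[\eta]+h=c_\alpha\ \text{ on }\sigma_\alpha,\qquad \int_{\sigma_\alpha}\eta=\Delta_\alpha,\qquad\alpha=1,\dots,q.
\end{equation}
It is unique, because $L[\eta,\eta]<0$ for nonzero $\eta$ of total mass zero. Let $X$ be the monic polynomial whose zeros are the $2q$ edges, and $Y(\lambda)=\Im X^{1/2}(\lambda+i0)$. The inversion formula for the Cauchy integral \cite{Mu} gives
\begin{equation}\label{inv}
\eta=\frac{\varphi}{Y},\qquad \varphi(\lambda)=\frac1{2\pi^2}\,\mathrm{p.v.}\!\int_\sigma\frac{h'(\mu)Y(\mu)}{\lambda-\mu}d\mu+\text{a polynomial of degree}<q .
\end{equation}
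By uniqueness, the $q$ coefficients of the polynomial can be chosen to give any $\Delta$. By Privalov's theorem, $\|\varphi\|_{C^\gamma(\sigma)}\le C(\|h\|+|\Delta|)$. Define
\begin{equation}\label{F}
F[h,\Delta]=\frac\beta2\Big(L[\eta,\eta]+(h,\eta)\Big)+\Big(\frac\beta2-1\Big)(\log\rho,\eta),\qquad\eta=\eta_{h,\Delta}.
\end{equation}
Put $\mathcal Dh=2\eta_{h,0}$, and let $\omega_\alpha$ be $\eta_{0,\Delta}$ for the $\alpha$th basis vector $\Delta$. With $I_\alpha[h]=(h,\omega_\alpha)$ and $\mathcal A_{\alpha\alpha'}=-L[\omega_\alpha,\omega_{\alpha'}]$, linearity gives
\begin{align}\label{F2}
F[h,\Delta]={}&\frac\beta8(\mathcal Dh,h)+\frac12\Big(\frac\beta2-1\Big)(\mathcal Dh,\log\rho)\\
&-\frac\beta2(\mathcal A\Delta,\Delta)+\frac\beta2(\Delta,I[h])+\Big(\frac\beta2-1\Big)(\Delta,I[\log\rho]).\notag
\end{align}
The matrix $\mathcal A$ is positive definite on the hyperplane $\sum\Delta_\alpha=0$.

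We first prescribe the number of eigenvalues near each cut. For $\bar n\in\mathbb Z^q$ put $N=|\bar n|:=\sum n_\alpha$, which may differ from $n$, and
\begin{equation}\label{Qn}
Q_{\bar n}[h]=\int e^{\beta(h,\xi)/2}\prod_{i=1}^Ne^{-n\beta V(\lambda_i)/2}\prod_{i<j}|\lambda_i-\lambda_j|^\beta\,d\bar\lambda,\qquad\xi=\sum_{i=1}^N\delta_{\lambda_i}-n\rho .
\end{equation}
The integral is over $\lambda_1<\dots<\lambda_N$ with $n_\alpha$ points in $\sigma_{\alpha,\varepsilon}$; it is zero if some $n_\alpha<0$. Let
\[
\bar\mu=(\mu_1,\dots,\mu_q),\quad \mu_\alpha=\int_{\sigma_\alpha}\rho,\qquad \varkappa=\frac{2\pi(\pi\beta)^{\beta/2-1}}{\Gamma(\beta/2)} .
\]

\begin{theorem}\label{t:1}
Let $V$ satisfy C1. There are $\kappa=\kappa(V,\beta,\gamma)>0$ and numbers $\mathcal Z_n>0$, independent of $h$ and $\bar n$, such that for each fixed $A$, uniformly in $\|h\|+\max_\alpha|n_\alpha-n\mu_\alpha|\le\log^An$,
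\begin{equation}\label{t1}
Q_{\bar n}[h]=\mathcal Z_n\,\big(\varkappa n^{\beta/2-1}\big)^{|\bar n|-n}\,e^{F[h,\bar n-n\bar\mu]}\,\big(1+O(n^{-\kappa})\big).
\end{equation}
Moreover,
\begin{equation}\label{Zn}
\log\mathcal Z_n=\frac{\beta n^2}2\mathcal E[V]+\Big(\frac\beta2-1\Big)\big(\log n!+n(\log\rho,\rho)\big)+n\log\varkappa+r_n,
\end{equation}
where $r_{n+1}-r_n=O(n^{-\kappa})$.
\end{theorem}

To include the outposts, set
\begin{equation}\label{E}
E_s(k)=k\Big(1-\frac\beta2\Big)-\frac{k+\beta k(k-1)/2}{2m_s},\qquad u_s=\frac{2m_s-1}\beta-m_s .
\end{equation}
Since $E_s(k+1)-E_s(k)=\beta(u_s-k)/(2m_s)$, the set of integers $k\ge0$ which maximize $E_s$ is
\[
\mathcal K_s=\{0\}\ \text{ if }u_s<0,\qquad\mathcal K_s=\mathbb Z\cap[u_s,u_s+1]\ \text{ if }u_s\ge0 .
\]
Let $E_*$ be the sum over $s$ of the maximal values, and $\mathcal K=\mathcal K_1\times\dots\times\mathcal K_p$. For $\bar k\in\mathbb Z_{\ge0}^p$ put
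\begin{align}
w_{\bar k}&=\varkappa^{-|\bar k|}\prod_{s<s'}|e_s-e_{s'}|^{\beta k_sk_{s'}}\prod_s\frac1{k_s!}\int_{\mathbb R^{k_s}}\prod_{i<j}|x_i-x_j|^\beta\prod_ie^{-\beta a_sx_i^{2m_s}}dx_i,\label{w}\\
\Theta_{n,\bar k}[h]&=w_{\bar k}\,e^{\frac\beta2\sum_sk_sh(e_s)}\sum_{\bar n\in\mathbb Z^q,\ |\bar n|=n-|\bar k|}\exp F\Big[h+2\sum_sk_s\log|\cdot-e_s|,\ \bar n-n\bar\mu\Big],\label{Th}
\end{align}
and $\Theta_n[h]=\sum_{\bar k\in\mathcal K}\Theta_{n,\bar k}[h]$. This is a finite sum of theta series, and it depends on $n$ only through the fractional parts of the $n\mu_\alpha$. Without outposts, $E_*=0$ and $\Theta_n[h]=\sum_{|\bar n|=n}e^{F[h,\bar n-n\bar\mu]}$.

We can now state the main theorem.

\begin{theorem}\label{t:2}
Let $\beta>0$ and let $V$ satisfy C1. There is $\kappa>0$ such that, uniformly for $h$ in bounded subsets of $C^{1,\gamma}(\mathbb R)$,
\begin{align}
Z_{n,\beta}[h]&=\frac{\Theta_n[h]}{\Theta_n[0]}\big(1+O(n^{-\kappa})\big),\label{t2}\\
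Q_{n,\beta}[V]&=n!\,\mathcal Z_n\,n^{E_*}\,\Theta_n[0]\big(1+O(n^{-\kappa})\big).\label{t2Q}
\end{align}
The numbers of eigenvalues in small fixed neighborhoods of $e_1,\dots,e_p$ equal $\bar k\in\mathcal K$ with probability $\Theta_{n,\bar k}[0]/\Theta_n[0]+O(n^{-\kappa})$.
\end{theorem}

Suppose that there are no outposts, or that $\beta\ge2$, in which case all $u_s<0$. By (\ref{F2}), the right side of (\ref{t2}) then has the form found in \cite{S:13} for generic $V$, whatever the zeros of $\rho$. If in addition $q=1$, then for \emph{every} $h\in C^{1,\gamma}(\mathbb R)$ the variable $(h,\xi)$ converges in law to a Gaussian with
\[
\text{mean }\ \Big(\frac12-\frac1\beta\Big)(\mathcal Dh,\log\rho)\qquad\text{and variance }\ \frac1\beta(\mathcal Dh,h).
\]
So the conditions imposed in \cite{BLS} at the critical points are not necessary. A factor $(\lambda-z)^{2k}$ in $\rho$, $z\in\sigma$, only adds $(2/\beta-1)k\,(h(z)-I_1[h])$ to the mean.

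An outpost with $m_s=1$ carries exactly $\lfloor1/\beta\rfloor$ eigenvalues with probability tending to one, unless $1/\beta$ is an integer. If it is, the values $1/\beta-1$ and $1/\beta$ both occur with probabilities bounded away from zero. This includes the case $\beta=1$ left open in \cite{FGSW}.

\begin{remark}
We do not identify $r_n$ beyond the bound on its increments. It cancels in (\ref{t2}). For generic $V$, the expansions of $Q_{n,\beta}[V]$ in \cite{S:13,BG} are more precise than (\ref{Zn}) and (\ref{t2Q}).
\end{remark}

The proofs in \cite{Jo,S:13,BG,BLS} invert the linearized loop equation, which requires division by $\rho$. We add eigenvalues one at a time instead, by a map which leaves a neighborhood of $\{\rho=0\}$ untouched. Near the zeros of $\rho$ only a rough bound on $\xi$ is then needed. Theorem \ref{t:1} is proved in Section \ref{s:2}, and Theorem \ref{t:2} is deduced from it in Section \ref{s:3}. The four lemmas used on the way are proved in Section \ref{s:4}.

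\section{Proof of Theorem \ref{t:1}}\label{s:2}

Throughout, $n$ is large, and the positive constants $C,c,\kappa$ may change from line to line. A quantity is \emph{polylogarithmic} if it is at most $\log^Cn$. Put $Q^N[f]=\sum_{|\bar n|=N}Q_{\bar n}[f]$. Let $\mathbf P_{N,f}$ be the law of $N$ points in $\sigma_\varepsilon$ with density proportional to the integrand of (\ref{Qn}) for $h=f$. Denote by $\|\xi\|_*$ the supremum of $|\xi(I)|$ over intervals $I$. Integration by parts gives, on any interval,
\begin{equation}\label{BV}
\Big|\int\varphi\,d\xi\Big|\le\|\xi\|_*\Big(\sup|\varphi|+\int|\varphi'|\Big).
\end{equation}

\begin{lemma}\label{l:rig}
Let $\log n\le t\le n^{1/2}$ and $|N-n|\log n+\sup|f|\le t$. With $\mathbf P_{N,f}$-probability at least $1-e^{-t}$,
\[
\|\xi\|_*\le Ct\log n,\qquad\max_in\zeta(\lambda_i)\le Ct,\qquad\min_{i\ne j}|\lambda_i-\lambda_j|\ge e^{-Ct}.
\]
The same holds if the points range over $\mathbb R$ instead of $\sigma_\varepsilon$.
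\end{lemma}

We use the scales
\begin{equation}\label{scales}
D=n^{1/100},\qquad K=\lceil D^3\rceil,\qquad M=\lceil D^{40}\rceil,\qquad\delta=n^{-c_0}.
\end{equation}
Here $c_0=c_0(V)>0$ is so small that $\delta^{-C}\le D^{1/4}$ for each of the finitely many exponents $C=C(V)$ which occur below. It is important that $D,K,M$ do not depend on $V$.

The next lemma says that averages of local functions of the gaps have values independent of $V$. Fix a point $y_0$ in each piece. For a given piece put
\[
b=n\rho(y_0),\qquad i_0=\Big\lfloor n\int_{-\infty}^{y_0}\rho\Big\rfloor,\qquad g_j=b(\lambda_{i_0+j+1}-\lambda_{i_0+j}),\quad0\le j<M .
\]
Since $M^2/n\to0$, the bound $\|\xi\|_*\le3D$ implies
\begin{equation}\label{pos}
|b(\lambda_{i_0+i}-y_0)-i|\le\|\xi\|_*+2,\qquad0\le i\le M.
\end{equation}
Let $\mathcal J=\mathbb Z\cap[M/3,2M/3]$. For a function $\Psi$ of $2K+1$ variables put
\[
\langle\Psi\rangle=|\mathcal J|^{-1}\sum_{j\in\mathcal J}\Psi(g_{j-K},\dots,g_{j+K}).
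\]
As a reference we take the probability measure $\nu$ with density proportional to $e^{-\beta H}$ on the convex set $\mathcal C$, where
\begin{align}\label{nu}
&H(x)=\sum_{0\le i<k\le M}\psi\Big(\frac{x_k-x_i}{k-i}\Big),\qquad\psi(t)=t-1-\log t,\\
&\mathcal C=\{x:\ x_0=0,\ x_M=M,\ |x_i-i|\le10D,\ x_{i+1}-x_i\ge e^{-D}\}.\notag
\end{align}
We write $\nu\langle\Psi\rangle$ for the $\nu$-mean of $\langle\Psi\rangle$ computed with $g_j=x_{j+1}-x_j$.

\begin{lemma}\label{l:lln}
Let $|N-n|\log n+\|f\|_{C^1}\le D^{1/2}$. Let $\Psi$ be Lipschitz with constant $K^3$ in each variable on $(0,50D]^{2K+1}$. Then $|\langle\Psi\rangle-\nu\langle\Psi\rangle|\le2/D$ with $\mathbf P_{N,f}$-probability at least $1-1/D$.
\end{lemma}

Call a smooth function $\eta$ \emph{admissible} if it vanishes within distance $\delta$ of $\{\rho=0\}$ and $\|\eta\|_{C^3}\le\delta^{-6}$. Let $\bar\eta\in\mathbb R^q$ be the vector of its integrals over the cuts. Any test function can be replaced by the potential of an admissible function:

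\begin{lemma}\label{l:app}
Let $\|h\|$, $|\Delta|$ and $|N-n|$ be polylogarithmic, and $\eta=\eta_{h,\Delta}$. Let $h^\circ=h-c_\alpha$ on $\sigma_{\alpha,\varepsilon}$, with $c_\alpha$ from (\ref{eta}). There is an admissible $\eta^\delta$ such that $\bar\eta^\delta=\Delta$, $\|\eta^\delta\|_{C^3}\le\delta^{-5}$, $\|\eta-\eta^\delta\|_{L^{3/2}}\le n^{-\kappa}$, and
\[
\sum_{|\bar n|=N}\Big|Q_{\bar n}[h^\circ]-Q_{\bar n}\big[-2L[\eta^\delta]\big]\Big|\le n^{-\kappa}Q^N\big[-2L[\eta^\delta]\big].
\]
\end{lemma}

The central step is the computation of the cost of one additional eigenvalue.

\begin{proposition}\label{p:ins}
Let $\eta$ be admissible and supported in one piece, with $\int\eta=1$. Let $\|f\|_{C^2}\le\delta^{-7}$ and $|N-n|\le\delta^{-1}$. Put
\[
S=\frac\beta2\big((f,\eta)-L[\eta,\eta]\big)+\Big(\frac\beta2-1\Big)(\log(n\rho),\eta).
\]
Then
\begin{equation}\label{ins}
\sum_{|\bar n|=N}\Big|\varkappa^{-1}e^{-S}Q_{\bar n+\bar\eta}\big[f-2L[\eta]\big]-Q_{\bar n}[f]\Big|\le n^{-\kappa}Q^N[f].
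\end{equation}
\end{proposition}

The proof combines a change of variables, in the spirit of \cite{S:14,BFG,BLS}, with two devices of statistical physics: particle insertion \cite{Wi} and the acceptance ratio \cite{Be}.

\medskip
\textit{Proof. Step 1: the map.} Let $u(x)=n\int_{-\infty}^x\rho$ and $\tilde u(x)=u(x)+\int_{-\infty}^x\eta$. Both increase strictly on the piece which carries $\eta$. On this piece define
\[
T_-(x)=\tilde u^{-1}(u(x)),\qquad T_+(x)=\tilde u^{-1}(u(x)+1).
\]
The map $T_-$ is the identity within $\delta$ of the left end of the piece, and $T_+$ is the identity within $\delta$ of the right end. We extend them by the identity beyond these ends. By (S1), the inverse function theorem and the choice of $c_0$,
\begin{equation}\label{T}
\|T_--\mathrm{id}\|_{C^3(-\infty,y_0+c]}+\|T_+-\mathrm{id}\|_{C^3[y_0-c,\infty)}\le D/n .
\end{equation}

Take a configuration $\bar\lambda$ with $\|\xi\|_*\le2D$, an index $j\in\mathcal J$, and a point $y\in(\lambda_{i_0+j},\lambda_{i_0+j+1})$. Let $T=T_-$ to the left of $y$ and $T=T_+$ to the right of $y$. This map opens the interval $J=[T_-(y),T_+(y)]$ and sends $n\rho$ to $(n\rho+\eta)\mathbf 1_{J^c}$. We have $\int_J(n\rho+\eta)=1$. By (\ref{pos}),
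\begin{equation}\label{flat}
n\rho+\eta=b\,(1+O(M/n))\ \text{ on }J,\qquad\ell:=|J|=b^{-1}(1+O(M/n)).
\end{equation}
The new configuration $\bar\lambda'$ consists of the points $T(\lambda_i)$ and the midpoint $y'$ of $J$. Its fluctuation measure is
\begin{equation}\label{xi'}
\xi'=\eta+T_*\xi+\chi,\qquad\chi:=\delta_{y'}-(n\rho+\eta)\mathbf 1_J .
\end{equation}
For fixed $j$ the map $(\bar\lambda,y)\mapsto\bar\lambda'$ is injective and changes $\bar n$ to $\bar n+\bar\eta$. Its Jacobian is $(1+O(D/n))\prod T'(\lambda_i)$.

\smallskip
\textit{Step 2: the change of weight.} Let $L^\circ[\cdot,\cdot]$ be $L[\cdot,\cdot]$ with the diagonal removed. By (\ref{zeta}), the logarithm of the integrand of $Q_{\bar n}[f]$ equals
\[
\frac\beta2\Big(L^\circ[\xi,\xi]+(f,\xi)-n^2L[\rho,\rho]\Big)-n\beta\sum\zeta(\lambda_i).
\]
The last sum is not changed by our map. Denote this integrand by $\mathcal W(\bar\lambda)$, and the integrand of $Q_{\bar n+\bar\eta}[f-2L[\eta]]$ by $\mathcal W'(\bar\lambda')$. Put
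\[
G(x,x')=\log\frac{T(x)-T(x')}{x-x'},\qquad G(x,x)=\log T'(x).
\]
Then (\ref{xi'}) gives the identity
\begin{align*}
L^\circ[\xi',\xi']-2L[\eta,\xi']={}&L^\circ[\xi,\xi]-L[\eta,\eta]+\iint G\,d\xi d\xi-\sum\log T'(\lambda_i)\\
&+2L[\chi,T_*\xi]+L^\circ[\chi,\chi].
\end{align*}
By (\ref{BV}) and (\ref{T}), $(f,\xi')=(f,\eta)+(f,\xi)+O(D^3/n)$. By (\ref{flat}) and scaling, $L^\circ[\chi,\chi]$ equals $\log b$ plus an absolute constant, up to $O(M/n)$. Since $T'=n\rho/\big((n\rho+\eta)\circ T\big)$,
\begin{align*}
\sum\log T'(\lambda_i)&=\int n\rho\log(n\rho)-\int_{J^c}(n\rho+\eta)\log(n\rho+\eta)+O(D^2/n)\\
&=\log b-(\log(n\rho),\eta)-1+O(M/n).
\end{align*}

The remaining terms depend essentially on the $2K$ nearest points. Let $r=(r_i^\pm)_{i\le K}$, where
\[
r_i^-=b(y-\lambda_{i_0+j+1-i}),\qquad r_i^+=b(\lambda_{i_0+j+i}-y).
\]
With $\Lambda(s)=\log(1+1/s)$, define
\begin{equation}\label{U}
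U(r)=\sum_{i,k=1}^K\Lambda(r_i^-+r_k^+)+\sum_\pm\sum_{i=1}^K\log\frac{r_i^\pm+1/2}{r_i^\pm+K+1/2}+\log\binom{2K}K .
\end{equation}
At the lattice point $r_i^\pm=i-1/2$ the sums over $k$ telescope, and both $U$ and $\nabla U$ vanish. In Step 3 we show that
\begin{equation}\label{loc}
\frac12\iint G\,d\xi d\xi+L[\chi,T_*\xi]=U(r)+c_K+O(1/D),
\end{equation}
where $c_K$ is bounded and depends only on $K$. The terms $\log b$ enter with total coefficient $\beta/2+(1-\beta/2)=1$. Hence
\begin{equation}\label{cv}
\mathcal W'(\bar\lambda')\,d\bar\lambda'=c_*\,e^{S+\beta U(r)+O(1/D)}\,\mathcal W(\bar\lambda)\,d\bar\lambda\;b\,dy,
\end{equation}
where $c_*$ depends only on $K$ and $\beta$, and $c\le c_*\le C$.

\smallskip
\textit{Step 3: proof of (\ref{loc}).} If $x,x'$ are on the same side of $y$, then $G$ and its derivatives up to order two are $O(D/n)$ by (\ref{T}). The function $\tau=T-\mathrm{id}-\ell\mathbf 1_{(y,\infty)}$ is continuous and $|\tau'|\le D/n$. For $x<y<x'$,
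\[
G(x,x')=\Lambda\Big(\frac{x'-x}\ell\Big)+\log\Big(1+\frac{\tau(x')-\tau(x)}{x'-x+\ell}\Big).
\]
For $i,k\in\{0,1\}$, the derivative $\partial_x^i\partial_{x'}^k$ of the last term is $O(D/n)(x'-x+\ell)^{-i-k}$. Let $\xi_\pm$ be the image of $\xi$ restricted to $\pm(x-y)>0$ under $x\mapsto|x-y|/\ell$. Applying (\ref{BV}) in both variables, we get
\[
\frac12\iint G\,d\xi d\xi=\iint\Lambda(s+s')\,\xi_-(ds)\xi_+(ds')+O(D^3n^{-1}\log n).
\]

At distance $s\ell$ from $J$, the potential of $\delta_{y'}-\ell^{-1}\mathbf 1_J$ equals
\[
\phi(s)=\log(s+1/2)-\int_0^1\log(s+s')\,ds',\qquad|\phi'(s)|\le C\min\{s^{-1/2},s^{-3}\}.
\]
By (\ref{flat}), $\chi$ differs from this measure by a density on $J$ of mass zero and size $O(M/(n\ell))$. Outside $J$, the potential of that density has supremum and variation $O(M/n)$. Next, $\mathrm{dist}(T(x),J)=|x-y|(1+O(D/n))$, and such a relative error changes $\phi(s)$ by $O(D/n)(1+s)^{-2}$. Since $|\xi_\pm|([0,s])\le C(s+D)$, we obtain
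\[
L[\chi,T_*\xi]=(\phi,\xi_-+\xi_+)+O(DM/n).
\]

Let $s_1^\pm<s_2^\pm<\dots$ be the atoms of $\xi_\pm$. We replace $\xi_\pm$ by $\xi_\pm^K=\sum_{i\le K}\delta_{s_i^\pm}-\mathbf 1_{[0,K]}$. All these measures have distribution functions of size $O(D)$. The distribution function $v_\pm$ of $\xi_\pm-\xi_\pm^K$ is $O(sM/n)$ for $s\le K/2$. We integrate by parts in both variables and use $\int_0^\infty\Lambda''(s+s')ds'=1/(s(s+1))$. This shows that the replacement changes the two main terms above by at most
\[
CD\sum_\pm\int_0^\infty\frac{|v_\pm(s)|}{s(s+1)}ds\le CD\Big(\frac Mn\log K+\frac DK\Big)\le\frac CD .
\]
Moreover,
\[
\phi(s)-\int_0^K\Lambda(s+s')ds'=\log(s+1/2)-\int_K^{K+1}\log(s+s')ds'=\log\frac{s+1/2}{s+K+1/2}+O(K^{-2}).
\]
Therefore, with a constant $c_K$ depending only on $K$,
\[
\iint\Lambda\,d\xi_-^Kd\xi_+^K+(\phi,\xi_-^K+\xi_+^K)=U\big((s_i^\pm)\big)+c_K+O(1/K).
\]
At the lattice point the distribution functions of $\xi^K_\pm$ are at most $\min\{s,1\}$ in modulus. So the left side is bounded there, while $U=0$. Thus $c_K$ is bounded. Finally, $s_i^\pm=r_i^\pm(1+O(M/n))$ and $|r_i^\pm\,\partial U/\partial r_i^\pm|\le CK$, so passing from $(s_i^\pm)$ to $r$ costs $O(K^2M/n)$. By (\ref{scales}) all errors are $O(1/D)$, and (\ref{loc}) follows.

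\smallskip
\textit{Step 4: averaging.} Put
\[
B(r)=\frac{\min\{1,r_1^-,r_1^+\}}{1+e^{\beta U(r)}}\quad\text{if }r_1^\pm>0,\qquad B(r)=0\quad\text{otherwise}.
\]
We have $|\partial U/\partial r_i^\pm|\le K/(r_1^-+r_1^+)+C$. Hence $B$ and $Be^{\beta U}$ take values in $[0,1]$, and their partial derivatives are $O(K)$ on the cone $r_1^\pm\le\dots\le r_K^\pm$. The following two functions of the gaps therefore satisfy the hypothesis of Lemma \ref{l:lln}:
\begin{align*}
\Psi_+&=g_j\int_0^1(Be^{\beta U})(r)\,dt,&r_i^-&=tg_j+\sum_{k=1}^{i-1}g_{j-k},&r_i^+&=(1-t)g_j+\sum_{k=1}^{i-1}g_{j+k},\\
\Psi_-&=B(r),&r_i^-&=\sum_{k=0}^{i-1}g_{j-k}-\frac12,&r_i^+&=\sum_{k=1}^ig_{j+k}-\frac12 .
\end{align*}
The numbers $A_\pm=\nu\langle\Psi_\pm\rangle\in[0,2]$ depend only on $n$ and $\beta$.

\begin{lemma}\label{l:low}
$A_+\ge c(\beta)>0$.
\end{lemma}

Multiply (\ref{cv}) by $B(r)$. Integrate over $y$ and over the configurations $\bar\lambda$ with given $\bar n$ and $\|\xi\|_*\le2D$, and average over $j\in\mathcal J$.

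On the right, $\mathcal W$ is integrated against $\langle\Psi_+\rangle\mathbf 1_{\|\xi\|_*\le2D}$, which is at most 2 by (\ref{pos}). On the left, $\mathcal W'$ is integrated against a function of $\bar\lambda'$ with values in $[0,1]$. We claim that this function equals $\langle\Psi_-\rangle+O(1/D)$ when $\|\xi'\|_*\le D$. Indeed, given such $\bar\lambda'$ and $j$, define $y$, $\bar\lambda$ and $r$ by inverting the increasing maps $(T_-+T_+)/2$ and $T_\pm$. If $r_1^\pm>0$, we obtain a preimage of $\bar\lambda'$, and $\|\xi\|_*\le2D$ by (\ref{xi'}). Otherwise there is no preimage and $B(r)=0$. In both cases, by (\ref{T}) and (\ref{flat}), each $r_i^\pm$ differs by $O(M/n)$ from its value in the definition of $\Psi_-$, taken at the gaps of $\bar\lambda'$. This changes $B$ by $O(K^2M/n)$, which proves the claim.

Write $Q'_{\bar n}=e^{-S}Q_{\bar n+\bar\eta}[f-2L[\eta]]$ and $Q'=\sum_{|\bar n|=N}Q'_{\bar n}$. Lemma \ref{l:rig} with $t=D^{1/2}$ and Lemma \ref{l:lln}, applied to $\mathbf P_{N,f}$ and $\mathbf P_{N+1,f-2L[\eta]}$, now give
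\begin{equation}\label{bal}
\sum_{|\bar n|=N}\big|A_-Q'_{\bar n}-c_*A_+Q_{\bar n}[f]\big|\le\frac CD\big(Q'+Q^N[f]\big).
\end{equation}

\smallskip
\textit{Step 5: the constant.} Since $A_\pm$ and $c_*$ do not depend on $V$, we may find the relation between them from $V=\lambda^2/2-1$. Here $\rho=(2\pi)^{-1}\sqrt{4-\lambda^2}$, and $\eta_{0,1}$ is the arcsine density. It satisfies $L[\eta_{0,1}]=0$ on $[-2,2]$ and $(\log\rho,\eta_{0,1})=-\log2\pi$. Take $N=n$, $f=0$ and $\eta=\eta^\delta_{0,1}$. Lemma \ref{l:app} gives
\[
Q'=(n/2\pi)^{1-\beta/2}\,Q^{n+1}[0]\,(1+O(n^{-\kappa})).
\]
By Lemma \ref{l:rig}, we may extend the integrals $Q^n[0]$ and $Q^{n+1}[0]$ from $\sigma_\varepsilon$ to $\mathbb R$ with relative error $O(1/n)$. With $a=n\beta/2$, Mehta's formula \cite{Fo} evaluates the extended $Q^N[0]$ as
\[
\frac{e^{aN}}{N!}(2\pi)^{N/2}a^{-N/2-\beta N(N-1)/4}\prod_{j=1}^N\frac{\Gamma(1+j\beta/2)}{\Gamma(1+\beta/2)} .
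\]
Stirling's formula yields $Q^{n+1}[0]/Q^n[0]=2\pi a^{\beta/2-1}\Gamma(\beta/2)^{-1}(1+O(1/n))$. Thus $Q'=\varkappa Q^n[0](1+O(n^{-\kappa}))$, and (\ref{bal}) implies
\[
\varkappa A_-=c_*A_++O(n^{-\kappa}).
\]
By Lemma \ref{l:low}, $A_-\ge c$. We return to the given $V$ and divide (\ref{bal}) by $\varkappa A_-$. This shows first that $Q'\le CQ^N[f]$, and then gives (\ref{ins}). $\square$

\medskip
We now iterate the proposition. For an admissible $\eta$ with $\bar\eta\in\mathbb Z^q$, define a vector indexed by $\{\bar n:|\bar n|=n\}$:
\[
\Phi_\eta(\bar n)=\frac{Q_{\bar n+\bar\eta}[-2L[\eta]]}{Q^n[0]}\,\varkappa^{-(1,\eta)}\exp\Big\{\frac\beta2L[\eta,\eta]-\Big(\frac\beta2-1\Big)(\log(n\rho),\eta)\Big\}.
\]
Note that $\|\Phi_0\|_{\ell^1}=1$. We claim that
\begin{equation}\label{Phi}
\|\Phi_\eta-\Phi_0\|_{\ell^1}\le n^{-\kappa}\quad\text{if }\|\eta\|_{C^3}\le C\delta^{-5}\text{ and }\|\eta\|_{L^1}\text{ is polylogarithmic.}
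\end{equation}

Suppose first that $\eta$ has an integer mass on every piece. Adding and subtracting copies of a fixed bump of mass one in each piece, we write $\eta=\sum\pm\eta_i$. The number of terms is polylogarithmic, each $\eta_i$ is as in Proposition \ref{p:ins}, and all partial sums are admissible. For $f=-2L[\eta']$, (\ref{ins}) reads
\[
\|\Phi_{\eta'+\eta_i}-\Phi_{\eta'}\|_{\ell^1}\le n^{-\kappa}\|\Phi_{\eta'}\|_{\ell^1}.
\]
This allows us both to add and to remove $\eta_i$, and (\ref{Phi}) follows by iteration.

If $\rho$ has interior zeros, the masses of the pieces need not be integers. We use the fact that moving mass across such a zero costs little energy. Fix a small $c$. Let $\varphi$ be a smooth function which increases from 0 to 1 on $[\delta,2\delta]$, equals 1 on $[2\delta,c]$, decreases to 0 on $[c,2c]$, vanishes elsewhere, and satisfies $|\varphi^{(j)}|\le C\delta^{-j}$ for $j\le3$. For an interior zero $z$ put
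\[
\theta_z(z+x)=\frac{\varphi(|x|)}{l\,x},\qquad l=\int_0^\infty\frac{\varphi(x)}xdx\ge c\log n .
\]
Then $\theta_z$ is admissible, $\|\theta_z\|_{C^3}\le C\delta^{-4}$, and it has masses $-1$ and $1$ on the two sides of $z$. Integration by parts against the sine integral gives $|\widehat\theta_z(k)|\le Cl^{-1}\min\{k,1,(k\delta)^{-1}\}$ for $k>0$. Hence
\begin{equation}\label{a}
a:=-\frac\beta2L[\theta_z,\theta_z]=\frac\beta2\int_0^\infty|\widehat\theta_z(k)|^2\frac{dk}k\le\frac C{\log n}.
\end{equation}
Any $\eta$ in (\ref{Phi}) has the form $\eta''+\sum_zt_z\theta_z$, where $t_z\in[0,1)$ and $\eta''$ has integer masses on all pieces. We already know (\ref{Phi}) for $\eta''+\sum_zt_z\theta_z$ when all $t_z$ are integers with $|t_z|\le2\log n$. We pass to $t_z\in[0,1)$ one variable at a time, by a quantitative form of Carlson's theorem.

Fix the other variables and write $\Phi(t)$ for our vector as a function of $t=t_z$. Assume that $\|\Phi(t)-\Phi_0\|_{\ell^1}\le n^{-\kappa}$ at the integers $|t|\le2\log n$. Each component of $e^{at^2}\Phi(t)$ is the Laplace transform of a positive measure with compact support. So $\Phi$ is entire, $at^2+\log\|\Phi(t)\|_{\ell^1}$ is convex on $\mathbb R$, and
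\[
\|\Phi(t)\|_{\ell^1}\le e^{a(\Im t)^2}\|\Phi(\Re t)\|_{\ell^1}\le3e^{a(\Im t)^2},\qquad|\Re t|\le\log n .
\]
By (\ref{a}) there is $R_0\in\frac12+\mathbb Z$ with $c\log n\le R_0\le\log n$ and $aR_0\le1$. For $t_0\in(0,1)$, integrate
\[
\frac{(\Phi(t)-\Phi_0)\,e^{-t^2/R_0}}{(t-t_0)\sin\pi t}
\]
over the boundary of the square $|\Re t|,|\Im t|\le R_0$. On this contour the norm of the integrand is at most
\[
CR_0^{-1}\exp\{-(\pi-2)|\Im t|-(\Re t)^2/R_0\}\le CR_0^{-1}e^{-R_0}.
\]
We apply the residue theorem and use $|\sin\pi t_0|\le\pi|k-t_0|$ for $k\in\mathbb Z$. This gives
\[
\|\Phi(t_0)-\Phi_0\|_{\ell^1}\le C(R_0n^{-\kappa}+e^{-R_0}).
\]
There are finitely many interior zeros, so (\ref{Phi}) holds with a smaller $\kappa$.

\smallskip
We can now prove (\ref{t1}). By Lemma \ref{l:rig} with $t=\log n$, there is $\bar n^0$ with $|\bar n^0|=n$ such that $\Delta^0:=\bar n^0-n\bar\mu=O(\log^2n)$ and $\Phi_0(\bar n^0)\ge\log^{-3q}n$. Given $h$ and $\bar n$, put $\Delta=\bar n-n\bar\mu$ and $N=|\bar n|$, and apply Lemma \ref{l:app} to
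\[
\eta=\eta_{h,\bar n-\bar n^0}=\eta_{h,\Delta}-\eta_{0,\Delta^0}.
\]
By (\ref{Phi}), $\Phi_{\eta^\delta}(\bar n^0)=\Phi_0(\bar n^0)(1+O(n^{-\kappa}))$. In particular, $Q_{\bar n}[-2L[\eta^\delta]]$ is at least the fraction $\frac12\log^{-3q}n$ of $Q^N[-2L[\eta^\delta]]$. So Lemma \ref{l:app} gives a relative error $O(n^{-\kappa})$ for this single term. In the exponent in the definition of $\Phi_{\eta^\delta}$ we may replace $\eta^\delta$ by $\eta$, since their masses agree and $\log\rho\in L^3(\sigma)$. Also $(h-h^\circ,\xi)=\sum c_\alpha\Delta_\alpha$ on the domain of $Q_{\bar n}$. Thus
\[
\frac{Q_{\bar n}[h]}{Q_{\bar n^0}[0]}=\big(\varkappa n^{\beta/2-1}\big)^{N-n}\exp\Big\{\frac\beta2\Big(\sum c_\alpha\Delta_\alpha-L[\eta,\eta]\Big)+\Big(\frac\beta2-1\Big)(\log\rho,\eta)+O(n^{-\kappa})\Big\}.
\]
By (\ref{eta}), $\sum c_\alpha\Delta_\alpha=(2L[\eta]+h,\eta_{h,\Delta})$. Hence the exponent equals $F[h,\Delta]-F[0,\Delta^0]+O(n^{-\kappa})$. This is (\ref{t1}) with $\mathcal Z_n=Q_{\bar n^0}[0]e^{-F[0,\Delta^0]}$.

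To prove (\ref{Zn}), take $\bar n$ with $|\bar n|=n+1$ and $\Delta'=\bar n-(n+1)\bar\mu$ bounded. We have $(V,\rho)=2L[\rho,\rho]=-2\mathcal E[V]$. So $Q_{\bar n}[0]$ with parameter $n+1$ equals $e^{\beta n\mathcal E[V]}Q_{\bar n}[-V]$ with parameter $n$. Since $\eta_{-V,\Delta'+\bar\mu}=\rho+\eta_{0,\Delta'}$,
\[
F[-V,\Delta'+\bar\mu]=F[0,\Delta']+\frac\beta2\mathcal E[V]+\Big(\frac\beta2-1\Big)(\log\rho,\rho).
\]
Applying (\ref{t1}) to both integrals, we get
\[
\frac{\mathcal Z_{n+1}}{\mathcal Z_n}=\varkappa n^{\beta/2-1}\exp\Big\{\frac\beta2(2n+1)\mathcal E[V]+\Big(\frac\beta2-1\Big)(\log\rho,\rho)+O(n^{-\kappa})\Big\},
\]
which is (\ref{Zn}). $\square$

\section{Proof of Theorem \ref{t:2}}\label{s:3}

As in \cite{Ey,FGSW}, we split the integral according to the number of eigenvalues at the outposts. Put
\[
\mathcal Q[h]=Q_{n,\beta}[V]\,Z_{n,\beta}[h]/n!,\qquad\mathcal U_s=\{y:|y-e_s|\le n^{-1/(2m_s)}\log n\}.
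\]
Thus $\mathcal Q[h]$ is the integral (\ref{Qn}) taken over all ordered $n$-tuples of real numbers. We use (S2) and Lemma \ref{l:rig} on $\mathbb R$ with $t=\log n$. Up to a factor $1+O(1/n)$, we may keep only the configurations which have $n_\alpha$ points in $\sigma_{\alpha,\varepsilon}$, $k_s$ points in $\mathcal U_s$ and no other points, with
\begin{equation}\label{range}
|\bar k|\le\log^3n,\qquad\max_\alpha|n_\alpha-n\mu_\alpha|\le\log^3n .
\end{equation}
Denote the points near the outposts by $y_l$, and let $\xi$ be built from the remaining points $\lambda_i$. By (\ref{zeta}),
\[
e^{-n\beta V(y_l)/2}\prod_i|y_l-\lambda_i|^\beta=\exp\{-n\beta\zeta(y_l)+\beta(\log|\cdot-y_l|,\xi)\}.
\]
So the contribution of given $\bar k$ and $\bar n$, where $|\bar n|=n-|\bar k|$, is
\[
\frac1{\prod k_s!}\int_{\prod\mathcal U_s^{k_s}}Q_{\bar n}\Big[h+2\sum_l\log|\cdot-y_l|\Big]\prod_{l<l'}|y_l-y_{l'}|^\beta\prod_le^{\beta h(y_l)/2-n\beta\zeta(y_l)}dy_l .
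\]
The test function here has a polylogarithmic norm on $\sigma_\varepsilon$, so Theorem \ref{t:1} applies uniformly.

We then replace each $y_l\in\mathcal U_s$ by $e_s$ in three places: in $F$, in $h(y_l)$, and in the factors which link different outposts. We also replace $\zeta$ by the leading term of (\ref{out}). By (\ref{F2}), $F$ is a continuous quadratic polynomial in $(h,\Delta)$. Hence, in the range (\ref{range}), these changes give a factor $1+O(n^{-\kappa})$. Finally we substitute $y_l=e_s+n^{-1/(2m_s)}x_l$. The resulting power of $n$, together with the factor $n^{(1-\beta/2)|\bar k|}$ from (\ref{t1}), is $n^{\sum_sE_s(k_s)}$. We obtain
\begin{equation}\label{sum}
\mathcal Q[h]=\mathcal Z_n\sum_{|\bar k|\le\log^3n}n^{\sum_sE_s(k_s)}\,\widetilde\Theta_{n,\bar k}[h]\,\big(1+O(n^{-\kappa})\big).
\end{equation}
Here $\widetilde\Theta_{n,\bar k}$ is (\ref{Th}) with the integrals in (\ref{w}) restricted to $|x_i|\le\log n$ and the sum restricted to (\ref{range}).

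Since $\mathcal A$ is positive definite on $\sum\Delta_\alpha=0$, the value of $F$ in (\ref{Th}) is at most $-c|\Delta|^2+C(1+|\bar k|^2)$, where $\Delta=\bar n-n\bar\mu$. Therefore
\[
\widetilde\Theta_{n,\bar k}[h]\le(C\log n)^{C(1+|\bar k|^2)}.
\]
For $\bar k\in\mathcal K$ the same bound on $F$ gives $\widetilde\Theta_{n,\bar k}[h]=\Theta_{n,\bar k}[h]+O(1/n)$. Also $\Theta_{n,\bar k}[h]\ge c$, because the sum contains a term with bounded $\Delta$. Each $E_s$ is a strictly concave quadratic polynomial, so
\[
\sum_sE_s(k_s)\le E_*-c(1+|\bar k|^2),\qquad\bar k\notin\mathcal K .
\]
Thus the terms with $\bar k\notin\mathcal K$ contribute $O(n^{E_*-\kappa})$ to the sum in (\ref{sum}), and
\[
\mathcal Q[h]=\mathcal Z_n\,n^{E_*}\Theta_n[h]\big(1+O(n^{-\kappa})\big).
\]
The case $h=0$ is (\ref{t2Q}), and the ratio $\mathcal Q[h]/\mathcal Q[0]$ gives (\ref{t2}). The last assertion follows on dividing a single term of (\ref{sum}) with $h=0$ by $\mathcal Q[0]$. $\square$

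\section{Auxiliary results}\label{s:4}

\textit{Proof of Lemma \ref{l:rig}.} The first half adapts Ameur's use of weighted Lagrange polynomials for the planar Coulomb gas \cite{Am}. The second half follows the idea of the discrepancy theorems of Blatt \cite{Bl} and Totik \cite{To} for polynomials with simple zeros.

Let $w=e^{-nV/2}$ and $\|P\|_w=\max_\sigma|P|w$. Let $g_\sigma$ be the Green function of $\mathbb C\setminus\sigma$ with pole at infinity. For a polynomial $P$ of degree $d\in\{N-1,N\}$, the function $\log|P|-nL[\rho]-(d-n)g_\sigma$ is subharmonic outside $\sigma$ and bounded at infinity. By the maximum principle it does not exceed $\log\|P\|_w$. By C1, $g_\sigma\le C(1+\zeta)$ on $\mathbb R$. Hence, for $z$ in any fixed disc and for all real $x$,
\begin{equation}\label{BW}
|P(z)|\le\|P\|_we^{nL[\rho](z)+Ct},\qquad|P(x)|w(x)\le\|P\|_we^{Ct-n\zeta(x)/2}.
\end{equation}
Since $L[\rho]$ is Lipschitz, Cauchy's estimate on circles of radius $1/n$ gives, on any fixed interval,
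\begin{equation}\label{Mar}
|(Pw)'|\le e^{Ct}\|P\|_w .
\end{equation}
In particular, $|P|w\ge\|P\|_w/2$ on a subinterval of $\sigma$ of length $e^{-Ct}$.

Regard the points as unordered, and put $P(z)=\prod(z-\lambda_i)$ and $P_j(z)=P(z)/(z-\lambda_j)$. Given the other points, $\lambda_j$ has a density proportional to $|P_jw|^\beta e^{\beta f/2}$. By the last remark, this density is at most $e^{Ct}(|P_j|w/\|P_j\|_w)^\beta$. By (\ref{BW}), the conditional probability that $|P_jw|(\lambda_j)\le s\|P_j\|_w$ is then at most
\[
e^{Ct}s^{\beta/2}\int e^{-n\beta\zeta/4}\le e^{Ct}s^{\beta/2}.
\]
Take $s=e^{-C_1t}$ with a large $C_1$. With probability at least $1-e^{-t}$ we get
\begin{equation}\label{Lag}
|P'(\lambda_j)|w(\lambda_j)=|P_jw|(\lambda_j)\ge e^{-C_1t}\|P_j\|_w\ge e^{-Ct}\|P\|_w\quad\text{for all }j.
\end{equation}
We work on this event. By (\ref{BW}), $n\zeta(\lambda_j)\le Ct$, so all points lie in a fixed interval. Since $P_j(\lambda_i)=0$ for $i\ne j$, (\ref{Mar}) gives $|\lambda_i-\lambda_j|\ge e^{-Ct}$.

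Let $P_0$ be the monic polynomial of degree $N-1$ whose zeros are the $i/(N-1)$-quantiles of $\rho$. On any interval, its zero counting measure differs from $n\rho$ by at most $|N-n|+3\le Ct/\log n$. For $z$ in a large fixed disc with $\Im z\ge1/n$, (\ref{BV}) gives
\[
\big|\log|P_0(z)|-nL[\rho](z)\big|\le Ct .
\]
As $|P_0(x)|\le|P_0(x+i/n)|$ for real $x$, we also have $|P_0w|(\lambda_j)\le e^{Ct}$. Lagrange interpolation and (\ref{Lag}) yield
\[
\Big|\frac{P_0(z)}{P(z)}\Big|=\Big|\sum_j\frac{P_0(\lambda_j)}{P'(\lambda_j)(z-\lambda_j)}\Big|\le\frac{e^{Ct}}{\|P\|_w}.
\]
Together with (\ref{BW}), this shows that $|L[\xi](z)-\log\|P\|_w|\le Ct$ for these $z$.

The function $L[\xi]$ is harmonic in the upper half-plane, so its gradient is $O(t/\Im z)$ for bounded $z$ with $\Im z\ge2/n$. The same then holds for the conjugate function $v(z)=\int\arg(z-x)\xi(dx)$. At a point $x+2i/n$ at distance one to the right of the support of $\xi$ we have $v=O(1)$. We integrate the gradient from there up to height one, then horizontally, then down. This gives $|v(x+2i/n)|\le Ct\log n$ for bounded $x$.

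Now $v/\pi$ is the Poisson integral of $u(x)=\xi((x,\infty))$, and $u(x')\le u(x)+Cn(x'-x)$ for $x'>x$. Let $u^*=\sup|u|$. Fix $C_2$ so that the Poisson kernel at height $2/n$ gives mass $3/4$ to $[-C_2/n,C_2/n]$. Take a bounded $x_1$ with $|u(x_1)|\ge u^*-1$. By the one-sided bound, $u\ge u^*-C$ on $[x_1-2C_2/n,x_1]$, or $u\le-u^*+C$ on $[x_1,x_1+2C_2/n]$. Evaluating $v$ above the center of this interval, we get $\frac34(u^*-C)-\frac14u^*\le Ct\log n$. Hence $\|\xi\|_*\le2u^*\le Ct\log n$. $\square$

\medskip
\textit{Proof of Lemma \ref{l:lln}.} We condition on the points outside a block and use convexity, as in the work of Bourgade, Erd\H os and Yau \cite{BEY}. Let $\mathcal G$ be the event that $\|\xi\|_*\le D$ and all distances between points are at least $e^{-D}$. By Lemma \ref{l:rig}, its probability is at least $1-e^{-\sqrt D}$. Let $x\mapsto\lambda(x)$ be the increasing affine map of $[0,M]$ onto $I=[\lambda_{i_0},\lambda_{i_0+M}]$, and define $x_i$ by $\lambda(x_i)=\lambda_{i_0+i}$. On $\mathcal G$, (\ref{pos}) shows that $x\in\mathcal C$ and $g_j=(x_{j+1}-x_j)(1+O(D/M))$. So we may compute $\langle\Psi\rangle$ from $x$, with an error $O(K^4D^2/M)=o(1/D)$.

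Fix all points except $\lambda_{i_0+1},\dots,\lambda_{i_0+M-1}$, in a position compatible with $\mathcal G$. Up to a constant, the logarithm of the ratio of the conditional density of $x$ to $e^{-\beta H}$ is
\[
\beta\sum_{0<i<M}\Big(W(x_i)+s_ix_i+\frac12f(\lambda(x_i))\Big),
\]
where
\[
s_i=\sum_{0\le k\le M,\,k\ne i}\frac1{i-k},\qquad W(x)=L[\xi\mathbf 1_{I^c}](\lambda(x))-L[n\rho\mathbf 1_I](\lambda(x)).
\]
Put $d(x)=\min\{x,M-x\}$. By (\ref{BV}), the first term of $W$ has derivative $O(D/d(x))$. In the variable $x$, the measure $n\rho\mathbf 1_I$ has a density $1+O(D/M)$ with derivative $O(1/n)$. Therefore
\[
W'(x)=-\log\frac x{M-x}+O\Big(\frac D{d(x)}\Big),\qquad s_i=\log\frac i{M-i}+O\Big(\frac1{d(i)}\Big).
\]
If $d(i)\ge20D$, the oscillation of $W(x_i)+s_ix_i$ on $\mathcal C$ is thus $O(D^2/d(i))$. For the other $O(D)$ indices we have $e^{-D}\le d(x_i)\le30D$, and the oscillation is $O(D^2)$. The terms with $f$ oscillate by $O(MD^2/n)$ in total. So the logarithm of the ratio has oscillation $O(D^3)$ on $\mathcal C$, and for every set $\mathcal B$
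\begin{equation}\label{cmp}
\mathbf P_{N,f}(\mathcal G\cap\{x\in\mathcal B\})\le e^{CD^3}\nu(\mathcal B).
\end{equation}

We use the following standard inequality \cite{Le}. Suppose that a probability measure on a convex set has density $e^{-\mathcal H}$ with $\mathrm{Hess}\,\mathcal H\ge\tau>0$. Then a function with Lipschitz constant $l$ deviates from its mean by more than $s$ with probability at most $2e^{-\tau s^2/(2l^2)}$.

We take the gaps as coordinates on the hyperplane $\sum g_j=M$. All terms of $H$ are convex, and the terms $\psi(g_j)$ alone give $\mathrm{Hess}\,H\ge(21D)^{-2}$ on $\mathcal C$. Each partial derivative of $\langle\Psi\rangle$ is $O(K^4/M)$, so $l^2\le CK^8/M$. Hence
\[
\nu\big(|\langle\Psi\rangle-\nu\langle\Psi\rangle|>1/D\big)\le2e^{-cM/(D^4K^8)}\le2e^{-cD^{12}}.
\]
With (\ref{cmp}) this proves the lemma. $\square$

\medskip
\textit{Proof of Lemma \ref{l:app}.} Set $\eta$ equal to zero within distance $2\delta$ of $\{\rho=0\}$, and convolve it with a mollifier supported in $[-\delta,\delta]$. Then restore the masses of the cuts by adding multiples of fixed bumps. Call the result $\eta^\delta$. By (\ref{inv}),
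\[
\|\eta-\eta^\delta\|_{L^{3/2}}\le C(\|h\|+|\Delta|)(\delta^\gamma+\delta^{1/6}),\qquad\|\eta^\delta\|_{C^3}\le C(\|h\|+|\Delta|)\delta^{-4}.
\]
Write
\[
h^\circ+2L[\eta^\delta]=(h^\circ+2L[\eta])+2L[\eta^\delta-\eta].
\]
The derivative of a logarithmic potential is a multiple of the Hilbert transform, which is bounded in $L^{3/2}$. So the second term has supremum and variation $O(n^{-\kappa})$ on $\sigma_\varepsilon$. For the same reason the first term is H\"older continuous with exponent $1/3$ and a polylogarithmic constant. It vanishes on $\sigma$ by (\ref{eta}).

Both $h^\circ$ and $L[\eta^\delta]$ have polylogarithmic suprema. By Lemma \ref{l:rig}, the event that $\|\xi\|_*$ and $\max n\zeta(\lambda_i)$ are at most $\log^Cn$ has probability at least $1-1/n$ under both $\mathbf P_{N,h^\circ}$ and $\mathbf P_{N,-2L[\eta^\delta]}$. On this event at most $(q+1)\|\xi\|_*$ points lie outside $\sigma$, and by (S2) they are within $n^{-c}$ of $\sigma$. With (\ref{BV}) we get $|(h^\circ+2L[\eta^\delta],\xi)|\le n^{-\kappa}$. So the two integrands agree on this event up to a factor $1+O(n^{-\kappa})$, and its complement carries at most the fraction $1/n$ of either integral. $\square$

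\medskip
\textit{Proof of Lemma \ref{l:low}.} The point $x^*=(0,1,\dots,M)$ belongs to $\mathcal C$ and $H(x^*)=0$. By convexity, $H((x+x^*)/2)\le H(x)/2$. Hence
\[
\int_{\mathcal C}e^{-\beta H/2}\le2^M\int_{\mathcal C}e^{-\beta H},
\]
and by Jensen's inequality the $\nu$-mean of $H$ is at most $CM$. Put
\[
H_j=\sum_{i\ne j}\psi\Big(\frac{x_j-x_i}{j-i}\Big),\qquad\text{so that}\quad\sum_jH_j=2H .
\]
Take $x$ with law $\nu$ and $j$ uniform in $\mathcal J$. By Markov's inequality, $H_j+H_{j+1}\le C_1(\beta)$ with probability at least $1/2$. It is enough to show that $\Psi_+\ge c$ for such $x$ and $j$. For them $c\le g_j\le C$, so we only need $U(r)\ge-C$ for all $r$ in the definition of $\Psi_+$.

In (\ref{U}) the only terms which are not convex are the $\log(r_i^\pm+1/2)$. Thus
\[
U(r)+\sum_{\pm}\sum_{i=1}^K\psi\Big(\frac{r_i^\pm+1/2}i\Big)
\]
is convex. It vanishes with its gradient at the lattice point, so it is nonnegative. It remains to bound the sum. Put $t_0=r_1^-+1/2\in[1/2,C]$. For $i\ge2$,
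\[
t':=\frac{r_i^-+1/2}i=\frac{(i-1)t+t_0}i,\qquad t=\frac{x_j-x_{j-i+1}}{i-1}.
\]
If $t\in[1/2,2]$, then $\psi(t')\le C(t'-1)^2\le C(\psi(t)+i^{-2})$. Otherwise $\psi(t)\ge c$, and convexity gives $\psi(t')\le\psi(t)+\psi(t_0)\le C\psi(t)$. The same holds for $r_i^+$, with $x_{j+1}$ in place of $x_j$. Summing over $i$, we get $U(r)\ge-C(1+H_j+H_{j+1})\ge-C$. $\square$

\end{document}
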